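\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{THEalpha}{Theorem}
\renewcommand{\theTHEalpha}{\Alph{THEalpha}}
\newtheorem{The}{Theorem}[section]
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[The]{Definition}
\newtheorem*{Question}{Question}
\newtheorem{Problem}{Problem}
\theoremstyle{remark}
\newtheorem{Rem}[The]{Remark}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
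\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}
\def\leq{\leqslant}
\def\geq{\geqslant}

\title[Real-analytic rigidity]{Real-analytic rigidity for some partially hyperbolic algebraic actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We decide whether the local rigidity theorem of Damjanovi\'c and Katok for higher rank actions on the torus holds in the real-analytic category. It holds if an ergodic element is semisimple on the neutral space, hence for every irreducible action. It fails for an explicit $\ZZ^2$ action on $\TT^{30}$. The positive part follows from a global theorem: a smooth conjugacy from an exponentially mixing affine map with isometric center to an analytic diffeomorphism is analytic. We also obtain analytic local rigidity for a class of affine actions of higher rank lattices and for isometric extensions.
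\end{abstract}
\maketitle

\section{Introduction}

Let $\alpha$ be an action of $\ZZ^k$ by automorphisms of $\TT^d$. It is called \emph{higher rank} if $\ZZ^k$ has a subgroup isomorphic to $\ZZ^2$ whose non-trivial elements all act ergodically. The \emph{neutral space} $E^0(\alpha)\subset\RR^d$ is the largest invariant subspace on which every element has all its eigenvalues on the unit circle. The action contains an Anosov element exactly when $E^0(\alpha)=0$. Two rigidity theorems, neither of which needs an Anosov element, are the starting point of this paper.

$\bullet$ The first concerns $\alpha$ itself.

\begin{The}[Damjanovi\'c--Katok \cite{DK1}]\label{thmDK}
For each higher rank action $\alpha$ there is an integer $l$ such that every $C^\infty$ action whose generators are sufficiently $C^l$-close to those of $\alpha$ is $C^\infty$-conjugate to $\alpha$.
\end{The}

$\bullet$ The second concerns extensions of $\alpha$. A map of $\TT^d\times\TT^s$ has the \emph{intersection property} if every torus $C^1$-close to some $\TT^d\times\{y\}$ meets its image.

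\begin{The}[Chen--Damjanovi\'c {\cite[Proposition 3.1 and Theorem A]{CD}}]\label{thmCD}
Let $\beta$ be a smooth $\ZZ^2$ action generated by $(x,y)\mapsto(A_ix,y+\tau_i(x))$, $i=1,2$. Assume that $\langle A_1,A_2\rangle$ is higher rank and that the means $\theta_i$ of $\tau_i:\TT^d\to\RR^s$ are rational, with least common denominator $M_0$. Then $\beta$ is $C^\infty$-conjugate to the action generated by $(x,y)\mapsto(A_ix,y+\theta_i)$. Moreover, for some $l$, a smooth action $\widetilde\beta$ sufficiently $C^l$-close to $\beta$ is $C^\infty$-conjugate to $\beta$ if $\widetilde\beta(\mathbf m)$ and $\widetilde\beta(\mathbf n)$ have the intersection property for two independent $\mathbf m,\mathbf n\in\ZZ^2\cap[-M_0,M_0]^2$.
\end{The}

Both proofs are KAM schemes in the smooth category. The usual analytic form of such a scheme is not available, because an ergodic automorphism preserves no bounded complex neighborhood of the torus.

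\begin{Question}
Is every small real-analytic perturbation of a higher rank action conjugate to it by a real-analytic diffeomorphism?
\end{Question}

To our knowledge this was open for every higher rank action on the torus with $E^0(\alpha)\neq0$. We show that the answer is yes for semisimple actions and no in general.

\subsection{Background on analytic rigidity}

For Anosov systems, analytic regularity goes back to de la Llave \cite{Ll97}. He proved that continuous solutions of the Liv\v sic equation with analytic data are analytic, and applied this to conjugacies in low dimension. His argument works along the stable and unstable foliations and gives no information in a neutral direction. We claim no novelty in the Anosov case.

In the partially hyperbolic case the known theorems end at $C^\infty$. Besides the two above, they include local rigidity for restrictions of Weyl chamber flows \cite{DK2}, and the theorem of Fisher and Margulis \cite{FM} on affine actions of higher rank lattices. The closest regularity result is due to Kalinin, Sadovskaya and Wang \cite{KSW}, who improve a $C^{1+\text{H\"older}}$ conjugacy to $C^\infty$ for a large class of ergodic toral automorphisms. Recently Rodriguez Hertz and Wang \cite{RHW} classified analytic actions of higher rank lattices that preserve an ergodic volume. Their analytic conjugacy is defined on an open set of full volume.

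\subsection{The main results}

From now on ``analytic'' means real-analytic.

\begin{THEalpha}\label{ThmA}
Let $\alpha$ be a higher rank $\ZZ^k$ action by automorphisms of $\TT^d$. Suppose that some ergodic element of $\alpha$ is diagonalizable over $\CC$ on $E^0(\alpha)$. Then there is an integer $l$ such that every analytic action sufficiently $C^l$-close to $\alpha$ is analytically conjugate to $\alpha$.
\end{THEalpha}

\begin{Rem}
Smallness is required only in $C^l$, and no width of analyticity is prescribed. Jordan blocks outside $E^0(\alpha)$ are allowed. The hypothesis holds if $\alpha$ is irreducible over $\QQ$, since the kernel of the nilpotent part of an element is a non-zero rational invariant subspace.
\end{Rem}

The hypothesis cannot be dropped.

\begin{THEalpha}\label{ThmB}
There are a higher rank $\ZZ^2$ action $\alpha$ by automorphisms of $\TT^{30}$ and entire, real, $\ZZ^{30}$-periodic maps $f_1,f_2$ with the following property. For every real $t\neq0$, the maps $\alpha(\mathbf e_i)+tf_i$, $i=1,2$, generate a volume preserving $\ZZ^2$ action which is $C^\infty$-conjugate to $\alpha$ but not analytically conjugate to $\alpha$.
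\end{THEalpha}

In view of Theorem \ref{thmDK}, this action is locally rigid in the smooth category and not in the analytic one.

\subsubsection{Homogeneous spaces and fibers}

Theorem \ref{ThmA} comes from a statement that needs neither smallness nor higher rank. Let $G$ be a connected Lie group with Lie algebra $\fg$, let $\Gamma$ be a cocompact lattice, and let $\mu$ be the Haar probability on $M=G/\Gamma$. An \emph{affine map} of $M$ has the form $a(g\Gamma)=g_0\sigma(g)\Gamma$, where $\sigma$ is an automorphism of $G$ with $\sigma(\Gamma)=\Gamma$. Its linear part is $L_a=\mathrm{Ad}(g_0)\,d\sigma$. Write $\fg=E^s(a)\oplus E^c(a)\oplus E^u(a)$ for the splitting by eigenvalues of modulus $<1$, $=1$ and $>1$, and set
\[
E^b(a)=\{X\in\fg:\ \sup\nolimits_{j\in\ZZ}|L_a^jX|<\infty\}\subset E^c(a).
\]
We call $a$ \emph{exponentially mixing} if there are $q,C,\delta>0$ such that
\begin{equation}\label{mix}
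\Big|\int (f\circ a^j)\,h\,d\mu\Big|\leq Ce^{-\delta|j|}\|f\|_{C^q}\|h\|_{C^q},\qquad j\in\ZZ,
\end{equation}
for all smooth $f,h$ with $\int f\,d\mu=0$.

\begin{defn}
A set $\cA$ of affine maps of $M$ satisfies condition \textbf{(S)} if $\fg$ is spanned by the spaces $E^s(a)$ and $E^u(a)$ for $a\in\cA$, together with the spaces $E^b(a)$ for the exponentially mixing $a\in\cA$.
\end{defn}

For example, \textbf{(S)} holds for a single exponentially mixing map that is diagonalizable over $\CC$ on $E^c(a)$.

\begin{THEalpha}\label{ThmC}
Let $\cA$ satisfy \textup{\textbf{(S)}}, and let $M'$ be an analytic manifold.
\begin{enumerate}
\item[(i)] If $H:M\to M'$ is a $C^\infty$ diffeomorphism and $HaH^{-1}$ is analytic for all $a\in\cA$, then $H$ is analytic.
\item[(ii)] Suppose also that $\cA$ contains an exponentially mixing map $a_*$ such that $1$ is not an eigenvalue of $L_{a_*}$. Let $N$ be a closed analytic manifold. If $H:M\times N\to M'$ is a $C^\infty$ diffeomorphism and $H(a\times\id)H^{-1}$ is analytic for all $a\in\cA$, then $H\circ(\id\times\psi)$ is analytic for some $\psi\in\mathrm{Diff}^\infty(N)$. One can take $\psi$ arbitrarily $C^1$-close to the identity.
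\end{enumerate}
\end{THEalpha}

\begin{Rem}
The correction $\psi$ is needed, since $\id\times\psi$ commutes with $a\times\id$. Theorem \ref{ThmB} shows that $E^b$ cannot be replaced by $E^c$ in \textbf{(S)}.
\end{Rem}

\subsubsection{Applications}

Ergodic automorphisms of tori and nilmanifolds are exponentially mixing \cite{Li,GS}. If $G$ is simple with finite center, so is the translation by any $g$ for which $\mathrm{Ad}(g)$ has an eigenvalue off the unit circle \cite[\S2.4]{KM}. Thus Theorem \ref{ThmC} applies to every non-trivial group of positive diagonal matrices acting on a compact quotient of $\mathrm{SL}(n,\RR)$, which is the setting of \cite{DK2}. We record three more consequences.

\begin{Cor}\label{CorLat}
Let $\Delta$ be a lattice in a connected semisimple Lie group with finite center whose simple factors all have real rank at least two. Let $\rho$ be an affine action of $\Delta$ on $M=G/\Gamma$, with $G$ a connected real algebraic group, and suppose that $\rho(\Delta)$ satisfies \textup{\textbf{(S)}}. Then every analytic action sufficiently $C^\infty$-close to $\rho$ is analytically conjugate to $\rho$. If $\rho(\Delta)$ contains a map $a_*$ as in Theorem \ref{ThmC}\textup{(ii)}, the same holds for $\rho\times\id_N$, for any closed analytic manifold $N$.
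\end{Cor}

\begin{Cor}\label{CorExt}
In Theorem \ref{thmCD}, suppose that $\beta$ and $\widetilde\beta$ are analytic and that $\langle A_1,A_2\rangle$ satisfies the hypothesis of Theorem \ref{ThmA}. Then the conjugacies can be chosen analytic.
\end{Cor}

\begin{Cor}\label{CorKSW}
Let $A$ be an ergodic automorphism of $\TT^d$ with irreducible characteristic polynomial. Every $C^{1+\text{H\"older}}$ diffeomorphism conjugating $A$ to an analytic diffeomorphism is analytic.
\end{Cor}

\subsubsection{The method}

For Theorem \ref{ThmC}(ii) we take from Chen and Damjanovi\'c \cite{CD} their treatment of averages in twisted cohomological equations over $a\times\id$. The fiber variable is a parameter, and the oscillating part of a solution is estimated by summing along orbits of $a$. The average over the base is invisible to the equation. It is bounded by the oscillating part because the relevant function has a zero for each value of the parameter. In \cite{CD} that zero comes from the intersection property, and here it comes from the choice of $\psi$. We apply this mechanism to the Taylor coefficients of a given conjugacy in the fiber directions, in place of the errors of a KAM iteration.

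Controlling neutral derivatives as distributions through exponential mixing, and then invoking elliptic regularity, is an idea of \cite{KS,FKS}; see also \cite{KSW}. The majorant argument is the classical one for analytic elliptic systems.

\subsection{Strategy of the proof}

Let $V$ be the matrix of $DH$ in the right-invariant frame. The conjugacy equation is nonlinear in $H$. However, $\Theta=V^{-1}dV$, which involves two derivatives of $H$, solves a cohomological equation with \emph{constant} twist, and the right-hand side is an analytic function of $(H,V)$ alone. We solve this equation with a loss of half a derivative, so half a derivative is gained overall.

Next we differentiate $m$ times along one vector field $Z$. If the orbit of $Z$ under $L_a$ is bounded or contracted, the constants do not depend on $m$. The $m$-th Taylor coefficient along $Z$ is then bounded by a universal polynomial in the earlier ones, and a majorant gives analyticity along $Z$. Condition \textbf{(S)} supplies enough directions.

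For Theorem \ref{ThmB} we use neutral Jordan blocks to find a $\ZZ^2$-orbit of frequencies which has size $J^2Q$ at the center of a disc of radius $J$, but only size $O(JQ)$ along its boundary. A function with Fourier support in such discs can fail to be analytic while its coboundaries, which are supported near the boundaries, are entire.

\subsection{Further discussion}

Our results do not classify the analytically rigid actions. The example in Theorem \ref{ThmB} has neutral Jordan blocks of size three, and we leave the following open.

\begin{Problem}
Does Theorem \ref{ThmA} hold when the Jordan blocks on $E^0(\alpha)$ have size at most two?
\end{Problem}

The method needs a loss of less than one derivative. It therefore does not cover the extensions with Diophantine fiber translations studied in \cite{DF}.

\subsection{Organization of the paper}

Section \ref{SecPre} collects standard facts. Section \ref{SecEq} states a local form of Theorem \ref{ThmC} and derives the equation for $\Theta$. Section \ref{SecLin} contains the linear estimate, and Section \ref{SecInd} proves the local theorem. The results stated above are deduced in Section \ref{SecProofs}.

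\subsection{Notation}

We put $d=\dim M$ and write $\partial_X$ for differentiation along a vector field $X$. The letter $C$ denotes constants that may change from line to line. In Section \ref{SecInd} they never depend on the order $m$.

\section{Preliminaries}\label{SecPre}

\subsection{Frames and affine maps}

Each $X\in\fg$ defines the vector field $x\mapsto\frac{d}{dt}\big|_{t=0}\exp(tX)x$ on $M$. These fields are analytic, preserve $\mu$, and trivialize $TM$. On $M\times\RR^s$ we use the frame $\fp=\fg\oplus\RR^s$, and $[\cdot,\cdot]$ denotes the bracket of vector fields. Thus $[\fp,\fp]\subset\fg$ and $[\RR^s,\fp]=0$.

An affine map $a$ preserves $\mu$. We write $a$ also for $a\times\id$, and $L=L_a\oplus\id$ for its linear part on $\fp$. Then
\begin{equation}\label{chain}
\partial_X(f\circ a)=(\partial_{LX}f)\circ a,\qquad X\in\fp.
\end{equation}

\subsection{Sobolev norms with parameters}

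Fix an open set $U\subset\RR^s$, $s\geq0$, and a compact set $K\subset U$. For a smooth function $f$ on $M\times U$ and $\rho\in\RR$, put
\[
\|f\|_\rho=\sup_{y\in K}\|f(\cdot,y)\|_{H^\rho(M)},\qquad [f](y)=\int_Mf(x,y)\,d\mu(x).
\]
Composition with $a$ and multiplication by a fixed smooth function are bounded in these norms. For $\rho>d/2$ the norm $\|\cdot\|_\rho$ dominates the supremum over $M\times K$ and is submultiplicative up to a constant. If $X_1,\dots,X_d$ is a basis of $\fg$, then
\begin{equation}\label{sob}
\|f\|_\rho\leq C\Big(\|f\|_{\rho-1}+\sum_i\|\partial_{X_i}f\|_{\rho-1}\Big),\qquad
\|f\|_{\rho-1/2}\leq\varepsilon\|f\|_\rho+C_\varepsilon\|f\|_0
\end{equation}
for $\rho\geq1$ and $\varepsilon>0$.

\begin{Lem}\label{LemMix}
If $a$ is exponentially mixing, there is $\delta'>0$ such that
\[
\|f\circ a^j\|_{-1/4}\leq Ce^{-\delta'|j|}\|f\|_{1/4}\qquad\text{whenever }[f]=0,\ j\in\ZZ.
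\]
\end{Lem}

\begin{proof}
The operator $f\mapsto(f-\int f\,d\mu)\circ a^j$ has norm at most $1$ on $L^2(M)$. By \eqref{mix} and Sobolev embedding, it has norm at most $Ce^{-\delta|j|}$ from $H^{q'}$ to $H^{-q'}$ for some $q'\geq1$. Interpolate, and apply the result for each $y$.
\end{proof}

\subsection{Analytic maps}

A closed analytic manifold embeds analytically in a Euclidean space, and the image has an analytic tubular retraction \cite{Mo,Gr}. Consequently, a smooth diffeomorphism between closed analytic manifolds can be $C^1$-approximated by analytic diffeomorphisms.

The next lemma is known; see \cite{Br,BCM}. We include a short proof.

\begin{Lem}\label{LemDir}
Let $Z_1,\dots,Z_n$ be analytic vector fields spanning each tangent space of an analytic manifold. If $f$ is smooth and $|\partial_{Z_i}^mf|\leq C^{m+1}m!$ for all $i$ and $m$, then $f$ is analytic.
\end{Lem}

\begin{proof}
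We use the analytic wave front set. It is invariant under analytic changes of coordinates, and it is empty exactly when $f$ is analytic \cite[\S\S8.4--8.5]{Ho}. Given a covector $\xi_0\neq0$ at a point, choose $i$ with $\xi_0(Z_i)\neq0$, and analytic coordinates in which $\partial_{Z_i}=\partial_1$. Take cutoffs $\chi_m$ with a fixed small support, equal to $1$ on a fixed neighborhood of the point, and with $|\partial_1^j\chi_m|\leq(Cm)^j$ for $j\leq m$ \cite[\S1.4]{Ho}. Leibniz's rule gives $|\partial_1^m(\chi_mf)|\leq(Cm)^m$ for $m\geq1$. Hence $|\widehat{\chi_mf}(\xi)|\leq(Cm/|\xi|)^m$ on a cone around $\xi_0$. By definition, $\xi_0$ is not in the analytic wave front set.
\end{proof}

\section{The differentiated conjugacy equation}\label{SecEq}

Sections \ref{SecEq}--\ref{SecInd} prove the following local form of Theorem \ref{ThmC}. Let $\pi$ denote the projection to $\RR^s$, both on $M\times\RR^s$ and on $\fp$.

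\begin{The}\label{ThmLoc}
Let $\cA$ satisfy \textup{\textbf{(S)}}. Let $H$ be a $C^\infty$ diffeomorphism of $M\times U$ onto an open set $\Omega\subset M\times\RR^s$ such that $F_a=HaH^{-1}$ is analytic on $\Omega$ for each $a\in\cA$. If $s>0$, assume that $\cA$ contains a map $a_*$ as in Theorem \ref{ThmC}\textup{(ii)}, and that for some $x_0\in M$
\begin{equation}\label{norm}
\pi H(x_0,y)=y\qquad\text{for all }y\in U.
\end{equation}
Then $H$ is analytic.
\end{The}

Since $F_a^{-1}$ is also analytic, we may assume that $\cA$ is closed under inversion. Embed $M$ analytically in a Euclidean space. Then $\cW=\Omega\times\mathrm{GL}(\fp)$ is an analytic submanifold of some $\RR^\nu$. Using the tubular retraction, we regard analytic functions on $\cW$ as analytic functions on a neighborhood of $\cW$.

Let $V:M\times U\to\mathrm{GL}(\fp)$ be the matrix of $DH$ in the frame $\fp$, and put
\[
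w=(H,V):M\times U\to\cW,\qquad \Theta_X=V^{-1}\partial_XV\quad(X\in\fp).
\]

\begin{Lem}\label{LemEq}
Fix $a\in\cA$. There are analytic functions $B_X$ and $\Phi_X$ on $\cW$, linear in $X\in\fp$, such that
\begin{align}
\partial_XH&=B_X(w),\label{eqH}\\
\Theta_X-L^{-1}(\Theta_{LX}\circ a)L&=\Phi_X(w).\label{eqTheta}
\end{align}
Moreover, for $X\in\fg$ and $Z\in\RR^s$,
\begin{equation}\label{eqSym}
\partial_Z(VX)=\partial_X(VZ)+[VX,VZ],
\end{equation}
where the bracket is taken pointwise in $\fp$.
\end{Lem}

\begin{proof}
For \eqref{eqH}, let $B_X(z,V)$ be the value at $z$ of the frame field $VX$, viewed as a vector in the ambient Euclidean space.

Let $\cJ:\Omega\to\mathrm{GL}(\fp)$ be the matrix of $DF_a$, which is analytic. Differentiating $H\circ a=F_a\circ H$ gives $(V\circ a)L=(\cJ\circ H)V$. Apply $\partial_X$ and use \eqref{chain}:
\[
\big((\partial_{LX}V)\circ a\big)L=\big((\partial_{VX}\cJ)\circ H\big)V+(\cJ\circ H)\,\partial_XV.
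\]
Multiplying on the left by the inverse of $(V\circ a)L=(\cJ\circ H)V$ gives \eqref{eqTheta}, with
\[
\Phi_X(z,V)=-V^{-1}\cJ(z)^{-1}(\partial_{VX}\cJ)(z)\,V.
\]
Finally, the identity $H_*[X,Z]=[H_*X,H_*Z]$ reads $V[X,Z]=\partial_X(VZ)-\partial_Z(VX)+[VX,VZ]$ in the frame. Since $[X,Z]=0$, this is \eqref{eqSym}.
\end{proof}

We write $\Theta$ and $\Phi$ for the restrictions of $X\mapsto\Theta_X$ and $X\mapsto\Phi_X$ to $\fg$. They take values in $\mathrm{Hom}(\fg,\mathrm{End}\,\fp)$. On this space define an invertible operator $T$ by $(T\vartheta)_X=L^{-1}\vartheta_{LX}L$. Then \eqref{eqTheta} gives
\begin{equation}\label{eqT}
\Theta-T(\Theta\circ a)=\Phi(w).
\end{equation}

\section{Twisted cohomological equations with parameters}\label{SecLin}

A derivative of \eqref{eqT} along $Z$ involves the derivative along $LZ$. For this reason we state the linear estimate for a sequence of unknowns.

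\begin{Pro}\label{ProLin}
Let $a$ be exponentially mixing, and let $T$ be an invertible operator on a finite-dimensional real vector space $E$. For every sufficiently large even integer $\ell$ there is a constant $C$ with the following property. Suppose that $u_j,\varphi_j:M\times U\to E$, $j\in\ZZ$, are smooth, that $\sup_j\|u_j\|_{\ell+1/4}<\infty$, and that
\[
u_j-T(u_{j+1}\circ a)=\varphi_j\qquad\text{for all }j.
\]
Then
\[
\sup_j\|u_j-[u_j]\|_{\ell-1/4}\leq C\sup_j\|\varphi_j\|_{\ell+1/4}.
\]
\end{Pro}

\begin{proof}
By shifting the index it suffices to estimate $u_0$. Put $S=\sup_j\|\varphi_j\|_{\ell+1/4}$. For $J\geq1$ the equation gives
\begin{align}
u_0&=\sum_{j=0}^{J-1}T^j(\varphi_j\circ a^j)+T^J(u_J\circ a^J),\label{fw}\\
u_0&=-\sum_{j=-J}^{-1}T^j(\varphi_j\circ a^j)+T^{-J}(u_{-J}\circ a^{-J}).\label{bw}
\end{align}
By \eqref{chain}, $\partial_X^\ell(f\circ a^j)=(\partial_{L^jX}^\ell f)\circ a^j$. Choose a basis $X_1,\dots,X_d$ of $\fg$ adapted to $E^s(a)\oplus E^c(a)\oplus E^u(a)$. We claim that each basis vector $X$ satisfies
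\begin{equation}\label{dirEst}
\|\partial_X^\ell u_0\|_{-1/4}\leq CS.
\end{equation}

\emph{Hyperbolic directions.} Fix $\lambda<1$ such that $|L^jX|\leq C\lambda^{|j|}$ for $X\in E^s(a)$, $j\geq0$, and for $X\in E^u(a)$, $j\leq0$. Take $\ell$ so large that $\lambda^\ell\|T^{\pm1}\|\leq\frac12$. For these $X$ and $j$,
\[
\|T^j\partial_X^\ell(f\circ a^j)\|_0\leq C2^{-|j|}\|f\|_\ell.
\]
Apply $\partial_X^\ell$ to \eqref{fw} in the stable case and to \eqref{bw} in the unstable case. Letting $J\to\infty$ gives $\|\partial_X^\ell u_0\|_0\leq CS$.

\emph{Center directions.} For $X\in E^c(a)$ we have $|L^jX|\leq C(1+|j|)^d$. Also $[\partial_{L^jX}^\ell f]=0$, since the frame fields preserve $\mu$. Lemma \ref{LemMix} therefore gives
\[
\|\partial_X^\ell(f\circ a^j)\|_{-1/4}\leq C(1+|j|)^{d\ell}e^{-\delta'|j|}\|f\|_{\ell+1/4},\qquad j\in\ZZ.
\]
Split $E=E_+\oplus E_-$ according to the eigenvalues of $T$ of modulus $\leq1$ and $>1$. The powers $T^j$ grow at most polynomially on $E_+$ for $j\geq0$, and they are bounded on $E_-$ for $j\leq0$. Use \eqref{fw} for the $E_+$-component and \eqref{bw} for the $E_-$-component. After applying $\partial_X^\ell$, the last terms tend to zero in $\|\cdot\|_{-1/4}$ and the sums are bounded by $CS$. This proves \eqref{dirEst}.

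Since $\ell$ is even, $\mathcal P=\sum_i\partial_{X_i}^\ell$ is elliptic on $M$. Its kernel consists of the constants. Indeed, the $\partial_{X_i}$ are skew-symmetric, so $\mathcal Pf=0$ implies $\partial_{X_i}^{\ell/2}f=0$, and then $\partial_{X_i}f=0$, for all $i$. The elliptic estimate, applied for each $y$, gives
\[
\|u_0-[u_0]\|_{\ell-1/4}\leq C\|\mathcal Pu_0\|_{-1/4}\leq CS.\qedhere
\]
\end{proof}

\section{The inductive scheme and proof of Theorem \ref{ThmLoc}}\label{SecInd}

\subsection{Taylor coefficients along a direction}

Fix $a\in\cA$ and a bounded set $\fB\subset\fp$ of one of the following types.
\begin{enumerate}
\item[(s)] $\fB$ is the unit ball of $E^s(a)$ for a norm in which $L\fB\subset\lambda\fB$ with $\lambda<1$.
\item[(b)] $a$ is exponentially mixing and $\fB=\{L^jZ_0:j\in\ZZ\}$ with $Z_0\in E^b(a)$.
\item[(f)] $a=a_*$ and $\fB=\{Z\}$, where $Z$ is a coordinate vector of $\RR^s$.
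\end{enumerate}
In types (b) and (f) we have $L\fB=\fB$. Fix an even integer $\ell\geq d+2$. In types (b) and (f), take it large enough for Proposition \ref{ProLin} to apply both to the operator $T$ in \eqref{eqT} and to $L^{-1}$ on $\fp$. Put $r=\ell+\frac34$, so that
\[
r-1=\ell-\tfrac14>\max\{d/2,1\},\qquad r-\tfrac12=\ell+\tfrac14.
\]

For $Z\in\fB$ write $f^{(m)}=\partial_Z^mf/m!$. \emph{In this section every norm includes a supremum over $Z\in\fB$.} Since $w$ is smooth, the numbers
\[
x_m=1+\max_{0\leq i\leq m}\|w^{(i)}\|_r,\qquad m\geq0,
\]
are finite. They are non-decreasing. For a constant $R\geq1$ chosen below, define formal series
\[
x(t)=\sum_{m\geq1}x_mt^m,\qquad
\sum_{m\geq1}p_mt^m=\sum_{k\geq1}(Rx(t))^k,\qquad
\sum_{m\geq1}q_mt^m=\sum_{k\geq2}(Rx(t))^k.
\]
Then $p_m=Rx_m+q_m$, and $q_m$ is a polynomial with non-negative coefficients in $x_1,\dots,x_{m-1}$. For $m\geq2$,
\begin{equation}\label{pq}
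q_m=R\sum_{i=1}^{m-1}p_ix_{m-i}\geq p_{m-1}\geq x_{m-1}\geq1.
\end{equation}

\begin{Lem}\label{LemComp}
Given finitely many analytic functions $\Psi$ on $\cW$, one can choose $R$ so that for each of them, and for all $m\geq1$ and $0\leq\rho\leq r$,
\[
\|\Psi(w)^{(m)}\|_\rho\leq C\big(\|w^{(m)}\|_\rho+q_m\big).
\]
In particular, $\|\Psi(w)^{(m)}\|_r\leq Cp_m$.
\end{Lem}

\begin{proof}
The $f^{(m)}$ are the Taylor coefficients of $f$ along the flow of $Z$. Hence, as formal series in $t$,
\[
\sum_{m\geq1}\Psi(w)^{(m)}t^m=\sum_{|\kappa|\geq1}\frac{(\partial^\kappa\Psi)(w)}{\kappa!}\Big(\sum_{m\geq1}w^{(m)}t^m\Big)^\kappa,
\]
where $\kappa$ runs over multi-indices in $\nu$ variables. The set $w(M\times K)$ is compact. By Cauchy's estimates, the derivatives of order at most $\ell+1$ of $\partial^\kappa\Psi/\kappa!$ are bounded on it by $CR_0^{|\kappa|}$, for some $R_0$. The chain rule gives $\|(\partial^\kappa\Psi)(w)/\kappa!\|_r\leq CR_0^{|\kappa|}$.

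There are at most $\nu^k$ multi-indices of length $k$, and $\|\cdot\|_r$ is submultiplicative up to a constant. So for large $R$, the terms with $|\kappa|\geq2$ contribute at most $Cq_m$ to the $\|\cdot\|_r$-norm of the coefficient of $t^m$. The terms with $|\kappa|=1$ contribute $D\Psi(w)w^{(m)}$.
\end{proof}

We fix $R$ for the functions $B_X$, $\Phi_X$, $V^{-1}$ and $[VX,VY]$, where $X,Y$ run over a basis of $\fp$ adapted to $\fg\oplus\RR^s$.

\begin{Lem}\label{LemJet}
For $m\geq2$,
\begin{align}
\|\Theta^{(m)}\|_0&\leq C\big(\|w^{(m)}\|_{r-1}+q_m\big),\label{jet1}\\
\|w^{(m)}\|_r&\leq C\big(\|\Theta^{(m)}\|_{r-1}+\|w^{(m)}\|_{r-1}+q_m\big).\label{jet2}
\end{align}
\end{Lem}

\begin{proof}
Let $X$ be a basis vector of $\fg$ and write $\mathrm{ad}_ZX=[Z,X]$. Commuting $\partial_X$ past $\partial_Z^m$ gives
\[
(\partial_Xw)^{(m)}=\sum_{i=0}^m\frac1{i!}\,\partial_{\mathrm{ad}_Z^iX}\,w^{(m-i)}.
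\]
The vector $\mathrm{ad}_Z^iX$ lies in $\fg$ and has norm at most $C^{i+1}$. Since $x_m$ is non-decreasing, for $m\geq1$ we get
\begin{equation}\label{comm}
\|(\partial_Xw)^{(m)}-\partial_Xw^{(m)}\|_{r-1}\leq Cx_{m-1},\qquad \|(\partial_Xw)^{(m)}\|_{r-1}\leq Cx_m.
\end{equation}
By Leibniz's rule,
\[
\Theta_X^{(m)}=V^{-1}(\partial_XV)^{(m)}+(V^{-1})^{(m)}\partial_XV+\sum_{i=1}^{m-1}(V^{-1})^{(i)}(\partial_XV)^{(m-i)}.
\]
Lemma \ref{LemComp}, \eqref{comm} and \eqref{pq} bound the last sum in $\|\cdot\|_{r-1}$ by $C\sum_ip_ix_{m-i}\leq Cq_m$. Applying \eqref{comm} to the first term and Lemma \ref{LemComp} to the second, we obtain
\begin{equation}\label{key}
\|\Theta_X^{(m)}-V^{-1}\partial_XV^{(m)}\|_{r-1}\leq C\big(\|w^{(m)}\|_{r-1}+q_m\big).
\end{equation}
As $r-1\geq1$, this implies \eqref{jet1}. It also bounds $\|\partial_XV^{(m)}\|_{r-1}$ by the right-hand side of \eqref{jet2}. From \eqref{eqH}, \eqref{comm} and Lemma \ref{LemComp},
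\[
\|\partial_XH^{(m)}\|_{r-1}\leq\|B_X(w)^{(m)}\|_{r-1}+Cx_{m-1}\leq C\big(\|w^{(m)}\|_{r-1}+q_m\big).
\]
Now \eqref{jet2} follows from the first inequality in \eqref{sob}.
\end{proof}

\subsection{The inductive step}

\begin{Pro}\label{ProStep}
There are $m_0\geq2$ and $C$ such that $x_m\leq Cq_m$ for all $m\geq m_0$.
\end{Pro}

\begin{proof}
\textbf{(I) Reduction to the $L^2$ norm.} We first show that for all large $m$,
\begin{equation}\label{half}
\|\Theta^{(m)}\|_{r-1}\leq C\big(\|\Phi(w)^{(m)}\|_{r-1/2}+\|\Theta^{(m)}\|_0\big).
\end{equation}
By \eqref{eqT} and \eqref{chain},
\begin{equation}\label{eqm}
\partial_Z^m\Theta-T\big((\partial_{LZ}^m\Theta)\circ a\big)=\partial_Z^m\big(\Phi(w)\big).
\end{equation}
In type (s) we have $LZ\in\lambda\fB$, so
\[
\|\Theta^{(m)}\|_{r-1}\leq C\lambda^m\|\Theta^{(m)}\|_{r-1}+\|\Phi(w)^{(m)}\|_{r-1}.
\]
This gives \eqref{half} once $C\lambda^m\leq\frac12$. In types (b) and (f), put
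\[
u_j=\frac1{m!}\,\partial_{L^jZ}^m\Theta,\qquad\varphi_j=\frac1{m!}\,\partial_{L^jZ}^m\big(\Phi(w)\big).
\]
All the vectors $L^jZ$ lie in the bounded set $\fB$. By \eqref{eqm}, Proposition \ref{ProLin} applies, with a constant independent of $m$. Since $\|[u_j]\|_{r-1}\leq C\|u_j\|_0$, we get \eqref{half} again.

Combining \eqref{jet2}, \eqref{half}, \eqref{jet1} and Lemma \ref{LemComp} yields
\[
\|w^{(m)}\|_r\leq C\big(\|w^{(m)}\|_{r-1/2}+q_m\big).
\]
The second inequality in \eqref{sob} then gives $\|w^{(m)}\|_r\leq C(\|w^{(m)}\|_0+q_m)$. We have $x_m\leq x_{m-1}+\|w^{(m)}\|_r$ and $x_{m-1}\leq q_m$. So it remains to prove
\begin{equation}\label{low}
\|w^{(m)}\|_0\leq Cq_m,\qquad m\geq2.
\end{equation}

\textbf{(II) Directions tangent to $M$.} In types (s) and (b) we have $Z\in\fg$ and $w^{(m)}=\frac1m\partial_Zw^{(m-1)}$. Thus $\|w^{(m)}\|_0\leq Cx_{m-1}\leq Cq_m$.

\textbf{(III) The fiber direction.} In type (f), $\partial_Z$ commutes with every $\partial_X$. By \eqref{eqH} and \eqref{eqSym}, for a basis vector $X$ of $\fg$,
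\[
mH^{(m)}=B_Z(w)^{(m-1)},\qquad m(VX)^{(m)}=\partial_X(VZ)^{(m-1)}+[VX,VZ]^{(m-1)}.
\]
Both right-hand sides have $\|\cdot\|_0$-norm at most $Cp_{m-1}\leq Cq_m$.

We are left with the columns $Ve$, where $e$ is a coordinate vector of $\RR^s$. Put $\gamma=\Theta_Ze=V^{-1}\partial_Z(Ve)$. Since $LZ=Z$ and $Le=e$, equation \eqref{eqTheta} gives
\begin{equation}\label{eqgamma}
\gamma^{(m-1)}-L^{-1}\big(\gamma^{(m-1)}\circ a\big)=\big(\Phi_Z(w)e\big)^{(m-1)}.
\end{equation}
The right-hand side has $\|\cdot\|_r$-norm at most $Cp_{m-1}\leq Cq_m$. Proposition \ref{ProLin}, applied to a constant sequence, bounds $\|\gamma^{(m-1)}-[\gamma^{(m-1)}]\|_{r-1}$ by $Cq_m$. Averaging \eqref{eqgamma} over $M$ bounds the $\fg$-component of $[\gamma^{(m-1)}]$ by $Cq_m$ as well, because $\id-L^{-1}$ is invertible on $\fg$. So with $c(y)=\frac1m\pi[\gamma^{(m-1)}](y)\in\RR^s$ we have
\[
\|\gamma^{(m-1)}-mc\|_{r-1}\leq Cq_m.
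\]
On the other hand,
\[
\gamma^{(m-1)}=mV^{-1}(Ve)^{(m)}+\sum_{i=1}^{m-1}(m-i)(V^{-1})^{(i)}(Ve)^{(m-i)},
\]
and the sum has norm at most $Cmq_m$ by Lemma \ref{LemComp} and \eqref{pq}. Therefore
\begin{equation}\label{avg}
\|(Ve)^{(m)}-Vc\|_{r-1}\leq Cq_m.
\end{equation}

The average $c$ is controlled by a zero, as in \cite{CD}. By \eqref{norm}, $\pi V(x_0,y)$ restricts to the identity on $\RR^s$ for every $y$. It follows that
\[
\pi(Ve)^{(m)}(x_0,y)=0,\qquad \pi V(x_0,y)c(y)=c(y).
\]
Since $r-1>d/2$, we may evaluate \eqref{avg} at $x_0$, and we find $|c(y)|\leq Cq_m$ on $K$. Then \eqref{avg} gives $\|(Ve)^{(m)}\|_0\leq Cq_m$. This completes the proof of \eqref{low}.
\end{proof}

\subsection{Proof of Theorem \ref{ThmLoc}}

Let $m_0$ and $C$ be as in Proposition \ref{ProStep}. By the implicit function theorem, the equation
\[
\xi=\sum_{1\leq m<m_0}x_mt^m+C\,\frac{(R\xi)^2}{1-R\xi}
\]
has a solution $\xi(t)=\sum_{m\geq1}\xi_mt^m$ holomorphic near $t=0$. Its coefficients are non-negative. They satisfy $\xi_m\geq x_m$ for $m<m_0$, and $\xi_m=Cq_m(\xi_1,\dots,\xi_{m-1})$ for $m\geq m_0$. By Proposition \ref{ProStep} and induction, $x_m\leq\xi_m$ for all $m$. Hence there is $C_1$ with
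\[
\sup_{M\times K}|\partial_Z^mH|\leq C_1^{m+1}m!\qquad\text{for all }m\geq0,\ Z\in\fB.
\]
Recall that $E^u(a)=E^s(a^{-1})$. By \textbf{(S)}, finitely many sets of types (s) and (b) span $\fg$, and the sets of type (f) span $\RR^s$. Lemma \ref{LemDir} shows that $H$ is analytic on the interior of $M\times K$. As $K\subset U$ was arbitrary, the theorem follows. \qed

\section{Proofs of Theorems \ref{ThmA}, \ref{ThmB} and \ref{ThmC}}\label{SecProofs}

\subsection{Proof of Theorem \ref{ThmC}}

We treat (i) as the case where $N$ is a point. Choose an analytic diffeomorphism $H_0:M\times N\to M'$ that is $C^1$-close to $H$, and replace $H$ by $H_0^{-1}H$. The hypothesis and the conclusion are unchanged, so we may assume that $M'=M\times N$ and that $H$ is as $C^1$-close to the identity as we wish. Part (i) is now Theorem \ref{ThmLoc} with $s=0$.

For (ii), fix $x_0\in M$ and a finite cover of $N$ by open sets $U_i$ whose closures lie in analytic charts $U_i'$. The $N$-component of $y\mapsto H(x_0,y)$ is a diffeomorphism $C^1$-close to the identity. Let $\psi$ be its inverse and put $H'=H\circ(\id\times\psi)$. Then $H'$ conjugates each $a\times\id$ to the same analytic map as $H$ does, and the $N$-component of $H'(x_0,y)$ is $y$. If $H$ is close enough to the identity, then $H'(M\times U_i)\subset M\times U_i'$ for all $i$. Theorem \ref{ThmLoc} applies in each chart, so $H'$ is analytic. \qed

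\subsection{Proofs of Theorem \ref{ThmA} and the corollaries}

\begin{proof}[Proof of Theorem \ref{ThmA}]
The commuting matrices $\alpha(\mathbf n)$ split $\RR^d$ into invariant subspaces $E_\chi$, indexed by homomorphisms $\chi:\ZZ^k\to\RR$, such that the eigenvalues of $\alpha(\mathbf n)$ on $E_\chi$ have modulus $e^{\chi(\mathbf n)}$. If $\chi\neq0$, then $E_\chi\subset E^s(\alpha(\mathbf n))$ for some $\mathbf n$. The remaining space is $E^0(\alpha)$. By hypothesis it lies in $E^b(a)$ for an ergodic element $a$, and $a$ is exponentially mixing \cite{Li}. So $\alpha(\ZZ^k)$ satisfies \textbf{(S)}. Theorem \ref{thmDK} provides a smooth conjugacy, which is analytic by Theorem \ref{ThmC}(i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorLat}]
The actions $\rho$ and $\rho\times\id_N$ are quasi-affine in the sense of \cite{FM}. By \cite[Theorem 1.1]{FM}, each smooth action sufficiently $C^\infty$-close to one of them is smoothly conjugate to it. Apply Theorem \ref{ThmC}, and note that $\id\times\psi$ commutes with $\rho\times\id_N$.
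\end{proof}

\begin{proof}[Proof of Corollary \ref{CorExt}]
Put $A^{\mathbf n}=A_1^{n_1}A_2^{n_2}$, $\theta(\mathbf n)=n_1\theta_1+n_2\theta_2\in\TT^s$ and $\beta_0(\mathbf n)=A^{\mathbf n}\times R_{\theta(\mathbf n)}$, where $R_\theta$ is translation by $\theta$. By Theorem \ref{thmCD}, it suffices to show that an analytic action $H\beta_0H^{-1}$, with $H$ smooth, is analytically conjugate to $\beta_0$.

The subgroup $\ker\theta$ has finite index. Its action on $\TT^d$ therefore satisfies \textbf{(S)} and contains an ergodic element, which does not have the eigenvalue $1$. Theorem \ref{ThmC}(ii) gives $\psi$, close to the identity in $C^1$, such that $H'=H\circ(\id\times\psi)$ is analytic. Conjugating the given action by $H'$, we obtain the analytic action $A^{\mathbf n}\times b_{\mathbf n}$, where $b_{\mathbf n}=\psi^{-1}R_{\theta(\mathbf n)}\psi$.

Now $b$ is an analytic action of the finite group $\ZZ^2/\ker\theta$. Write $b_{\mathbf n}=R_{\theta(\mathbf n)}+\omega_{\mathbf n}$ with $\omega_{\mathbf n}:\TT^s\to\RR^s$ small in $C^1$. Then $\omega_{\mathbf m+\mathbf n}=\omega_{\mathbf m}\circ b_{\mathbf n}+\omega_{\mathbf n}$. Let $\bar\omega$ be the mean of the $\omega_{\mathbf m}$ over the finite group. The map $h=\id+\bar\omega$ is an analytic diffeomorphism and satisfies $h\circ b_{\mathbf n}=R_{\theta(\mathbf n)}\circ h$. So $H'\circ(\id\times h^{-1})$ is the required conjugacy.
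\end{proof}

\begin{proof}[Proof of Corollary \ref{CorKSW}]
By \cite{KSW}, a $C^{1+\text{H\"older}}$ conjugacy between such an automorphism and a $C^\infty$ diffeomorphism is $C^\infty$. The eigenvalues of $A$ are simple, so $\{A\}$ satisfies \textbf{(S)}. Apply Theorem \ref{ThmC}(i).
\end{proof}

\subsection{Proof of Theorem \ref{ThmB}}

The perturbation is a skew product, as in de la Llave's examples of finite regularity \cite{Ll92}. Higher rank actions on $\TT^6$ with a neutral plane, which we use as a building block, appear in \cite{DK1}.

\textbf{Part 1. The action.} The conjugates of $\zeta=2\cos(2\pi/7)$ are real, and exactly one is positive. Hence the sextic field $\mathbb K=\QQ(\sqrt{-\zeta})$ has four real embeddings and one pair $\sigma_0,\bar\sigma_0$ of complex embeddings. The unit groups of $\mathbb K$ and $\QQ(\zeta)$ have ranks $4$ and $2$. So there are multiplicatively independent units $\epsilon_1,\epsilon_2$ of $\mathbb K$ with relative norm $1$ over $\QQ(\zeta)$. For $j\in\ZZ^2$ write $\epsilon^j=\epsilon_1^{j_1}\epsilon_2^{j_2}$. Under $\sigma_0$ the relative norm becomes the squared modulus, and thus $|\sigma_0(\epsilon^j)|=1$.

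Let $\cO\cong\ZZ^6$ be the ring of integers of $\mathbb K$. Let $W\cong\ZZ^4$ be the group of polynomials in $\eta=(\eta_1,\eta_2)$ with basis $1,\eta_1,\eta_2,|\eta|^2$, where $|\cdot|$ is the Euclidean norm. It is invariant under integer translations. So $\ZZ^2$ acts on $\Lambda=W\otimes\cO\cong\ZZ^{24}$ by
\[
j\cdot(P\otimes\omega)=P(\,\cdot+j)\otimes\epsilon^j\omega.
\]
Identify $\Lambda$ with the character group of $\TT^{24}$, and define automorphisms $A^j$ by $\langle n,A^jx\rangle=\langle j\cdot n,x\rangle$. Let $B^j$ be multiplication by $\epsilon^j$ on $\TT^6=(\cO\otimes\RR)/\cO$, and put
\[
\alpha(j)=A^j\times B^j.
\]
Translations act unipotently on $W$, so the eigenvalues of $\alpha(j)$ are the conjugates of $\epsilon^j$. For $j\neq0$ none of them is a root of unity. Hence $\alpha$ is higher rank.

\textbf{Part 2. The frequencies.} For $n\in\Lambda$ let $\|n\|$ be the largest modulus of a conjugate of one of its four coordinates in $\cO$. This extends to a norm on $\Lambda\otimes\RR$.

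Fix an integer $J\geq2$. Minkowski's convex body theorem, applied to four short intervals times a large disc, gives $\omega_J\in\cO\setminus\{0\}$ such that
\[
|\sigma(\epsilon^j\omega_J)|\leq1\qquad\text{for all real embeddings }\sigma\text{ and all }|j|\leq J+1.
\]
Put $Q_J=|\sigma_0(\omega_J)|$. The norm of $\omega_J$ is a non-zero integer, so $Q_J\geq1$. Define $n_J=(J^2-|\eta|^2)\otimes\omega_J$. The coordinates of $j\cdot n_J$ are
\begin{equation}\label{coord}
\big(J^2-|j|^2,\ -2j_1,\ -2j_2,\ -1\big)\,\epsilon^j\omega_J.
\end{equation}
It follows that $\|n_J\|=J^2Q_J$ and
\begin{equation}\label{sizes}
\|j\cdot n_J\|\leq J^2Q_J\ \text{ if }|j|\leq J,\qquad
\|j\cdot n_J\|\leq3JQ_J\ \text{ if }\big||j|-J\big|\leq1.
\end{equation}
The ratios of the coordinates in \eqref{coord} determine $j$ and $J$. Therefore the vectors $\pm j\cdot n_J$, for $j\in\ZZ^2$ and $J\geq2$, are pairwise distinct.

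\textbf{Part 3. The perturbation.} Fix $v\in\RR^6\setminus\{0\}$. Write $c_n(x)=\cos2\pi\langle n,x\rangle$ and $\Sigma_J=\{j\in\ZZ^2:|j|\leq J\}$, and set
\[
u_J=\sum_{j\in\Sigma_J}c_{j\cdot n_J}\,B^{-j}v,\qquad
u=\sum_{J\geq2}e^{-J^{3/2}Q_J}\,u_J.
\]
We have $|\Sigma_J|\leq CJ^2$, and $|B^jv|\leq e^{CJ}$ for $|j|\leq J+2$. By \eqref{sizes}, for each $m$,
\[
\|u\|_{C^m}\leq C_m\sum_{J\geq2}J^2e^{CJ}(J^2Q_J)^me^{-J^{3/2}Q_J}<\infty.
\]
So $u:\TT^{24}\to\RR^6$ is smooth. Its Fourier coefficient at $n_J$ is
\[
\tfrac12e^{-J^{3/2}Q_J}v=\tfrac12e^{-\|n_J\|/\sqrt J}\,v.
\]
These coefficients do not decay exponentially in $\|n_J\|$, so $u$ is not analytic.

For a generator $e\in\{\mathbf e_1,\mathbf e_2\}$ we have $c_n\circ A^e=c_{e\cdot n}$. Thus
\[
u_J\circ A^e-B^eu_J=\Big(\sum_{j\in\Sigma_J+e}-\sum_{j\in\Sigma_J}\Big)c_{j\cdot n_J}\,B^{e-j}v.
\]
All terms cancel except some with $\big||j|-J\big|\leq1$. Put $g_e=u\circ A^e-B^eu$. By \eqref{sizes}, on the complex strip of any width $\rho$ the series for $g_e$ is dominated by
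\[
C\sum_{J\geq2}J^2\exp\big(CJ+C\rho JQ_J-J^{3/2}Q_J\big)<\infty.
\]
Hence $g_e$ is entire. Let $h_t(x,z)=(x,z+tu(x))$ and $\alpha_t=h_t\alpha h_t^{-1}$. Then
\[
\alpha_t(e)(x,z)=\big(A^ex,\ B^ez+t\,g_e(x)\big).
\]
This is a volume preserving action of the form stated in the theorem, with $f_i(x,z)=(0,g_{\mathbf e_i}(x))$. It is smoothly conjugate to $\alpha$.

\textbf{Part 4. No conjugacy is analytic.} Suppose that $t\neq0$ and that an analytic diffeomorphism $h$ satisfies $h\alpha h^{-1}=\alpha_t$. Then $\phi=h_t^{-1}h$ is a smooth diffeomorphism commuting with the ergodic automorphism $S=\alpha(\mathbf e_1)$.

It is well known that such a map is affine, and we recall why. Write $\phi=\phi_0+\phi_1$ with $\phi_0$ linear and $\phi_1$ periodic. Then $\phi_1\circ S-S\phi_1$ is constant, so
\[
\widehat\phi_1(n)=S^i\,\widehat\phi_1\big((S^{T})^in\big)\qquad\text{for all }n\neq0,\ i\geq0.
\]
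By ergodicity, a non-zero integer vector has a non-zero unstable component for $S^T$ \cite{Ka}. Thus $(S^T)^in$ grows exponentially. Since $\phi_1$ is smooth, letting $i\to\infty$ gives $\widehat\phi_1(n)=0$.

Consequently $h_t=h\phi^{-1}$ is analytic, and so is $u$. This contradicts Part 3. \qed

\end{document}
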